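# The limit law and the tail of the mixing time in uniform finite quadrangulations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the mixing time of the lazy random walk on a uniform quadrangulation with $n$ faces, divided by $n$, converges in distribution. The limit is a constant times the mixing time of Liouville Brownian motion. The dual map has the same limit with a strictly larger constant. We also show that the probability that the mixing time exceeds $tn$ decays exponentially in $t$, up to $t$ of order $n$. The proofs combine peeling with Riemann uniformization.

## 1 Introduction

**Mixing times in uniform quadrangulations.** Let $Q_n$ be uniform among rooted planar maps with $n$ faces, all of degree 4, with multiple edges allowed. Let $Q_n^\dagger$ be its dual. On either graph $H$, the lazy random walk stays put with probability $1/2$ and otherwise follows a uniform incident half-edge. Write $P$ for its kernel and $\pi$ for its stationary law. For $\varepsilon\in(0,1)$, the uniform and total variation mixing times are
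$$\tau_H(\varepsilon)=\inf\Big\{k:\max_{x,y}\Big|\frac{P^k(x,y)}{\pi(y)}-1\Big|\le\varepsilon\Big\},\qquad \tau^{\rm TV}_H(\varepsilon)=\inf\{k:\max_x d_{\rm TV}(P^k(x,\cdot),\pi)<\varepsilon\}.$$
Let $\tau_H^{\rm rel}$ be the inverse spectral gap, and put $\mathbf t_H=(\tau_H(\varepsilon),\tau_H^{\rm TV}(\varepsilon),\tau_H^{\rm rel})$.

Lehéricy [L] proved that $\tau_{Q_n}(\varepsilon)$ and $\tau_{Q_n^\dagger}(\varepsilon)$ are at most $n^{3/2+o(1)}$ with high probability. He conjectured that all these times are $n^{1+o(1)}$. He also proposed the stronger statement that $\tau_{Q_n}(\varepsilon)$, suitably normalized, converges in distribution. His simulations suggested an exponential tail, and a growing correlation between the map and its dual. We prove all of these statements.

Let $\mu$ be the area measure of the unit-area $\sqrt{8/3}$-Liouville quantum gravity (LQG) sphere, parametrized by $\mathbb S^2$. Let $\mathcal L$ be the operator on $L^2(\mu)$ associated with $\int|\nabla f|^2$, so that $-\mathcal L/2$ generates Liouville Brownian motion [Be, GRV]. Let $\mathbf T$ be the triple of mixing and relaxation times of the semigroup $e^{-t\mathcal L}$.

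**Theorem 1.** *There is a constant $\sigma\in(1,\infty)$ such that, for every $\varepsilon\in(0,1)$,*
$$\frac1{8n}\big(\mathbf t_{Q_n},\mathbf t_{Q_n^\dagger}\big)\longrightarrow\big(\sigma^{-1}\mathbf T,\ \sigma\mathbf T\big)$$
*in distribution and with all moments. The coordinates of $\mathbf T$ are a.s. positive and finite. In particular, $\tau_{Q_n^\dagger}(\varepsilon)/\tau_{Q_n}(\varepsilon)\to\sigma^2>1$ in probability.*

The second theorem is not asymptotic. It reaches times of order $n^2$, the largest possible order.

**Theorem 2.** *For every $\varepsilon\in(0,1)$ there are $c,C>0$ such that, for all $n$ and $1\le t\le cn$,*
$$ce^{-Ct}\le\mathbb P\big(\tau_{Q_n}(\varepsilon)>tn\big)\le Ce^{-ct}.$$
*The upper bound holds for all $t$. The same bounds hold for $\tau_{Q_n}^{\rm rel}$.*

We do not compute $\sigma$ or the exact exponential rate. For the dual at finite $n$, we prove only a stretched exponential upper bound.

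**Green functions and conformal bottlenecks.** Let $\Delta$ be the nonnegative graph Laplacian of $Q_n$. Define $G_n(x,\cdot)$ as the solution of $\Delta G_n(x,\cdot)=\delta_x-\pi$ with $\pi$-mean zero. Set $\Gamma_n=\max_x\|G_n(x,\cdot)\|_{L^3(\pi)}$. Define $G_n^\dagger$ and $\Gamma_n^\dagger$ in the same way on the dual.

**Theorem 3.** *For all $n$ and $t$, $\mathbb P(\Gamma_n>t)\le Ce^{-ct}$ and $\mathbb P(\Gamma_n^\dagger>t)\le Ce^{-t^c}$.*

The bottlenecks that govern this bound are annuli of large conformal modulus, rather than the short cuts studied in [L].

Gluing unit squares turns a quadrangulation into a Riemann surface. Choose three distinct uniform faces, the *marks*, and identify the surface conformally with $\mathbb S^2$ so that their centres are $0,1,\infty$. Let $G_\mu$ be the kernel $-\frac1{2\pi}\log|x-y|$, with chordal distance, recentred to have $\mu$-mean zero in each variable. It inverts $\mathcal L$ on mean-zero functions.

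**Theorem 4.** *There is $\sigma\in(1,\infty)$ such that every sequence of sizes tending to infinity has a subsequence, and a coupling along it, with the following a.s. properties.*

1. *The stationary laws of $Q_n$ and $Q_n^\dagger$ converge to a measure $\mu$ which, up to a Möbius map, is the area measure of an LQG sphere.*
2. *The sequences $\Gamma_n$ and $\Gamma_n^\dagger$ are bounded.*
3. *$G_n\to\sigma^{-1}G_\mu$ and $G_n^\dagger\to\sigma G_\mu$, uniformly away from the diagonal.*

Let us place these results among earlier ones. Resistance and displacement estimates, sharp up to subpolynomial factors, are known for the uniform infinite triangulation [GM, GH]. Conformal structures of uniform maps are studied in [GR, C1, HS, HWWM]. Recent preprints prove convergence of embeddings for tree-weighted maps [H, HY] and FK maps [O1]. The closest analogue of Theorem 1 is the spectral convergence for FK–Ising maps in [O2], which concerns a different model. We use none of these results.

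Several ideas come from elsewhere. Peeling along a random path is due to Benjamini and Curien [BC]. Symmetry of Boltzmann maps was used for resistances by Budzinski and Lehéricy [BL]. Lemma 7 is in the spirit of [CM]. Lemma 19 adapts the compactness method of Murat and Tartar [MT]. Deducing limits of mixing times from heat kernels follows [CHK].

We use the following facts about the scaling limit. The map $Q_n$, with its stationary law and distances divided by $n^{1/4}$, converges in the Gromov–Hausdorff–Prokhorov (GHP) sense to a multiple of the Brownian sphere [LG, Mi]. This limit is a topological sphere [LGP], and its measure has full support and no atoms. It has the law of the LQG sphere with its metric, which induces the topology of $\mathbb S^2$ [MS].

**Plan of the paper.** Section 2 derives Theorem 1 and the upper bound in Theorem 2 from Theorems 3 and 4. Section 3 collects peeling estimates. Section 4 proves Theorem 3. Section 5 covers the map by patches that can be resampled, and completes the proof of Theorem 2. Section 6 proves Theorem 4.

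A *dart* is an oriented edge. *Balls* refer to the graph distance and include the faces incident to their vertices. *Discs* $B(z,r)$ and $\operatorname{diam}$ refer to the spherical metric. The *modulus* of an annulus is the extremal distance between its boundary components. The *energy* of a function is its Dirichlet integral on a surface, or $\sum_e du(e)^2$ on a graph. Constants $c,C$ may change from line to line.

## 2 Proof of the mixing time theorems

On either graph, the Green function $G$ acts on $L^2(\pi)$ and inverts $8n(I-P)$ on mean-zero functions. Therefore
$$\frac{P^k(x,y)}{\pi(y)}-1=\big\langle G(x,\cdot),f_k(G)G(y,\cdot)\big\rangle_\pi,\qquad f_k(s)=s^{-2}\Big(1-\frac1{8ns}\Big)_+^k.\tag{1}$$

*Proof of the upper bound in Theorem 2.* The operator norm of $G$ is at most $\Gamma$. With $t=k/8n$ we have $f_k(s)\le s^{-2}e^{-t/s}$, which increases on $(0,t/2]$. For $t\ge2\Gamma$, the absolute value of (1) is thus at most $e^{-t/\Gamma}$. Hence
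$$\tau^{\rm rel}\le8n\Gamma,\qquad\tau^{\rm TV}(\varepsilon)\le\tau(\varepsilon)\le1+8n\Gamma\max(2,\log(1/\varepsilon)).\tag{2}$$
Now apply Theorem 3. ∎

*Proof of Theorem 1.* Work in the coupling of Theorem 4. Remove a small neighbourhood of the diagonal from $G_n$ with a continuous cutoff. What remains converges uniformly. The removed part has small $L^2(\pi)$ norm in one variable, uniformly in the other, by the $L^3$ bound and the absence of atoms. So each iterated kernel $G_n^j$, $j\ge2$, converges uniformly to $\sigma^{-j}G_\mu^j$. Taking traces gives convergence of the largest eigenvalue, and hence of $\tau^{\rm rel}/8n$.

If $k/8n\to t>0$, then $f_k\to s^{-2}e^{-t/s}$ uniformly. Approximate this function by polynomials in (1). It follows that $P^k(x,y)/\pi(y)\to\mathsf p_{\sigma t}(x,y)$ uniformly, where $\mathsf p_t$ is the continuous kernel of $e^{-t\mathcal L}$. For the dual the limit is $\mathsf p_{t/\sigma}$.

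It remains to check that the limiting distances to equilibrium cross the level $\varepsilon$ exactly once. In terms of the nonzero eigenvalues of $\mathcal L$ and their eigenfunctions,
$$\max_{x,y}|\mathsf p_t(x,y)-1|=\max_x\sum_je^{-\lambda_jt}\varphi_j(x)^2.$$
This decreases continuously and strictly from $\infty$ to $0$.

The total variation distance is continuous, and tends to $1$ as $t\to0$ because $\mu$ has no atoms. It decreases strictly provided $\mathsf p_t>0$. If $\mathsf p_s(x,y)>0$, the same holds at later times, by continuity and $\mathsf p_r(y,y)\ge1$. So $\mathsf p_t(x,y)=0$ would force the analytic function $s\mapsto\mathsf p_s(x,y)$ to vanish identically, whereas it tends to $1$.

This proves convergence in law. Convergence of moments follows from (2) and Theorem 3. ∎

## 3 Peeling and density with the UIPQ

### 3.1 Preliminaries

We use lazy peeling; see [Bu, C2] for the facts recalled here. The number of quadrangulations with $m$ inner faces and a rooted, not necessarily simple, boundary of length $2p$ is $12^m8^ph(p)\kappa(m,p)$, where
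$$h(p)=p\,4^{-p}\binom{2p}p\asymp\sqrt p,\qquad\kappa(m,p)=\frac{2^{-2m-p}}{(2m+p)(2m+p+1)}\binom{2m+p+1}m.$$

An exploration is a sequence of maps $E_t$ with one hole, of perimeter $2p_t$. It starts from the root face with four unglued sides. We write $|E_t|$ for the number of faces, and call the map filling the hole the *unexplored part*.

At each step an algorithm, which may use independent randomness, selects a boundary side. Either a new face is glued to it, or it is glued to another boundary side. In the second case the hole splits in two, and we fill the one with fewer faces.

Let $\mathbb P_\infty$ be the law of the uniform infinite planar quadrangulation (UIPQ). Under $\mathbb P_\infty$, the chain $p_t$ jumps from $p$ to $p+j$ with probability $\nu(j)h(p+j)/h(p)$. Here $h$ is increasing and vanishes for $p\le0$, and $\nu$ is the centred law
$$\nu(1)=\frac23,\qquad\nu(-k-1)=\frac{(2k)!}{2\cdot4^kk!(k+2)!}\asymp(k+1)^{-5/2}.$$
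A jump $-k-1$ fills a hole of perimeter $2k$, equally likely on the left or on the right, with an independent Boltzmann map of weight $12^{-m}$. For $k\ge1$ its volume has mean $O(k^2)$ and exceeds $k^2$ with probability at least $c$. Since $h(p)/p$ is $\nu$-superharmonic, $1/p_t$ is a supermartingale. Let $H_q$ be the first time that $p_t=q$.

In $Q_n$, the unexplored part is uniform given its size and perimeter. The next lemma is the analogue of the density lemma in [L].

**Lemma 5.** *Consider a history ending at a region $E$ of half-perimeter $p$, with $|E|<n/2$. The ratio of its probabilities in $Q_n$ and in the UIPQ is at most $C$. It is at least $c$ if $p\le\sqrt n$, and it tends to $1$ as $(|E|+p^2)/n\to0$.*

*Proof.* The ratio is $\kappa(n-|E|,p)/\kappa(n,1)$. Use the local limit theorem for the binomial law. ∎

**Lemma 6.** *The following hold under $\mathbb P_\infty$, for every algorithm.*

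1. *Start from half-perimeter $p$, let $1\le s\le p/8$, and let $\theta$ be the first time that $|p_t-p|\ge s$. Then $\mathbb E\theta\le Cs^{3/2}$ and $\mathbb P(\theta\le\eta s^{3/2})\le C\eta$. The mean volume added strictly before $\theta$ is at most $Cs^2$.*
2. *From any $p\le q$, the mean volume added until $H_q$ is at most $Cq^2$.*
3. *For $s\ge1$, with probability at least $1-Ce^{-cq/s}$, at least $cq/s$ holes with more than $s^2$ faces are filled between $H_{\lceil q/2\rceil}$ and $H_q$.*

*Proof.* (1) Each step has probability at least $cs^{-3/2}$ of a jump with $k\in[2s,3s]$, which forces exit. Jumps larger than $2s$ have probability $O(s^{-3/2})$. The remaining increments have mean $O(s^{-1/2})$ and second moment $O(s^{1/2})$, and add a mean volume $O(s^{1/2})$. Doob's inequality and optional stopping give the claims.

(2) The drift at $p$ equals $\sum_jj\nu(j)(h(p+j)/h(p)-1)$. All terms are nonnegative, and those with $j\le-p$ sum to at least $cp^{-1/2}$. Hence $\mathbb EH_q\le Cq^{3/2}$. Each step adds a mean volume $O(\sqrt q)$.

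(3) By (1), $\mathbb E\theta\ge cs^{3/2}$. So with probability at least $c$ the exit is a jump with $k\in[2s,3s]$ that fills more than $s^2$ faces. Apply this to the successive climbs of height $\lceil s\rceil$. ∎

### 3.2 Distances

Let $D_n$ be the graph distance in $Q_n$ divided by $n^{1/4}$. Extend it to the surface by rounding to a nearest vertex.

**Lemma 7.** *Let $\delta>0$. For large $n$ there is an event $\mathcal G$ of the unrooted map, of probability at least $1-\delta$, with the following property. For every algorithm and every $q$, outside a part of $\mathcal G$ of probability $C_\delta e^{-c_\delta\sqrt n/q}$, the region $E_{H_q}$ exists, has at most $n/4$ faces, and has $D_n$-diameter at most $\delta$.*

*Proof.* By GHP convergence to a topological sphere, we can choose $\delta'\le\delta/2$, $\eta>0$ and $\mathcal G$ so that, for $D_n$:

- balls of radius $\delta'$ have at most $n/8$ faces;
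- balls of radius $\eta/10$ have at least $c_\delta n$ vertices;
- any two vertices outside a ball of radius $\delta'$ are joined by a path avoiding the concentric ball of radius $\eta$.

Stop at $H_q$, or earlier if the volume exceeds $n/4$. Call the region $E$. Its unexplored part $U$ has at least $n/3$ faces and is conditionally uniform. Let $y$ be a uniform vertex of $U$. By the bijection of [BDG], the distances in $U$ from $y$ to successive boundary vertices form a uniform $\pm1$ bridge with at most $2q$ steps. Its range is at least $\eta n^{1/4}/4$ with probability at most $Ce^{-c\eta^2\sqrt n/q}$.

On $\mathcal G$, at least $c_\delta n$ vertices of $U$ lie within $D_n$-distance $\eta/4$ of $\partial E$. Indeed, either all do, or $U$ contains a ball of radius $\eta/10$ centred at distance about $\eta/8$ from $\partial E$. If $\partial E$ has $D_n$-diameter at least $\eta$, each such $y$ gives a bridge with the above range. So this case has probability at most $C_\delta e^{-c_\delta\sqrt n/q}$.

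Otherwise $\partial E$ lies in a ball of radius $\eta$. The concentric ball of radius $\delta'$ is too small to contain $U$, so it contains $E$. Then $|E|\le n/8$, and we stopped at $H_q$. ∎

**Lemma 8.** *Let $\alpha>0$, $R\ge8$ and $1\le V\le n$.*

1. *The probability that some ball of radius $R$ in $Q_n$ has fewer than $V$ darts is at most $C_\alpha(n/V)(V/R^4)^\alpha$.*
2. *In the UIPQ, the probability that some ball of radius $R/2$, centred within distance $R$ of the root, has fewer than $V$ darts is at most $C_\alpha(V/R^4)^\alpha$.*

*Proof.* In the Schaeffer bijection, cover the corners of the tree by $O(n/V)$ blocks of $\lceil V\rceil$ consecutive corners. Each corner emits its own dart. The labels satisfy $\mathbb E|L_i-L_j|^{4k}\le C_k|i-j|^k$ [LGM, Lemma 4.4], and the graph diameter of a block is at most $2$ plus twice its label range. By chaining, a block has diameter at least $r$ with probability $O((V/r^4)^{\alpha'})$, for every $\alpha'$. A ball with fewer than $V$ darts contains no block. This proves (1).

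On the event in (2), for some dyadic $r\in[R/8,CV]$, a block of diameter in $[r,2r]$ lies within distance $Cr$ of the root. Take an independent uniform dart of $Q_n$ as root. The probability of this situation, together with the event that the ball of radius $2Cr$ at the root has at most $tr^4$ darts, is $O(tr^4V^{-1}(V/r^4)^{\alpha'})$. In the limit $n\to\infty$, that ball is larger with probability $O(1/t)$, since UIPQ hulls have mean volume $O(r^4)$ [L, Section 4.3]. Take $t=(r^4/V)^\alpha$ and sum over $r$. ∎

## 4 Conformal bottlenecks

### 4.1 Long necks are unlikely

For explored regions $E\subset E'$, say that $E'$ *insulates* $E$ if some Lipschitz function on the surface, of energy at most $1/100$, is $0$ on $E$ and $1$ on the unexplored part of $E'$. This can be read from $E'$. It is preserved when $E'$ grows or $E$ shrinks.

**Lemma 9.** *Under $\mathbb P_\infty$, start any algorithm from a region $E$ of half-perimeter $p$. Let $T$ be the first time that $E$ is insulated. Then $\mathbb E[p_T^{-1/2};T<\infty]\le(1-c)p^{-1/2}$.*

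*Proof. Step 1.* Let $\mathcal D$ be a finite quadrangulation whose boundary walk is cut into three arcs. Call an arc $I$ *remote* if the following holds. For every Lipschitz $u$ of energy at most $1/100$ that vanishes on the other two arcs, at least a third of the face centres are not joined to $I$ within $\{u\ge1\}$. We claim that some arc is remote.

Glue a thin collar along the boundary walk to obtain a closed disc. Extend $u$ constantly across the collar, which costs arbitrarily little energy. Map the disc conformally to an equilateral triangle of height $1$ whose sides are the three arcs. For some side $I$, a third of the centres are at distance at least $1/3$ from $I$. We may keep $I$ fixed along a sequence of collar widths tending to $0$. By Cauchy–Schwarz, some segment parallel to $I$, at distance less than $1/3$ from it, has $\int|\nabla u|<1$. Then $u<1$ on this segment, which separates those centres from $I$.

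*Step 2.* Let $p\ge100$. We show that, with probability at least $c$, every $E'$ insulating $E$ has $|E'|\ge|E|+cp^2$. This is an event of the unexplored map, so we may study it with an algorithm of our choice.

After revealing a face, peel its middle side, and add $1$ to two counters $L$ and $R$. After filling a hole of perimeter $2k$ on the left, peel the next side on the left and subtract $2k+2$ from $L$. Proceed symmetrically on the right. Both counters are centred under $\nu$, so the computation of Lemma 6(1) applies to them.

Take $s=\lfloor p/100\rfloor$. While $|L|,|R|<s$, the boundary sides not inherited from $E$ form an arc of length at most $4s+1$. With probability at least $c$, the counters first leave this range by filling a hole $\mathcal D$ with $k\in[10s,20s]\cap3\mathbb Z$ and at least $k^2$ faces. Cut its boundary into three equal arcs, the first containing all the new sides. The Boltzmann law is invariant under rotation, so the first arc is remote with conditional probability at least $1/3$.

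Suppose it is remote, and let $u$ witness that $E'$ insulates $E$. A face centre outside $E'$ is joined to infinity within $\{u=1\}$. If it lies in $\mathcal D$, it is therefore joined to the first arc. So $E'$ contains a third of the faces of $\mathcal D$.

*Step 3.* Return to the given algorithm. Let $\theta$ be the first time that $|p_t-p|\ge\eta p$, for a small constant $\eta$. If $\eta p\ge1$, Step 2 and Lemma 6(1) give $\mathbb P(\theta\le T)\ge c-C\eta^2\ge c/2$. If $\eta p<1$, then $\theta=1\le T$.

Put $Y=(p/p_{T\wedge\theta})^{1/2}$. Then $\mathbb EY^2\le1$, so $\mathbb EY\le1-\frac12\mathbb E(Y-1)^2\le1-c$. Finally, $p_t^{-1/2}$ is a supermartingale. ∎

A *neck of length $m$* is a sequence of disjoint nested closed annuli $A_1,\dots,A_m$, each of modulus at least $200$, such that no face meets two of them. Its *volume* is the smaller of the numbers of face centres in its two ends.

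**Proposition 10.** *There are random variables $\Xi_n\ge1$ with $\mathbb P(\Xi_n>t)\le Ce^{-ct}$ such that every neck in $Q_n$ of volume $V\ge1$ has length at most $\Xi_n+C\log(n/V)$.*

*Proof.* It suffices to find $a>0$ such that a neck of length $m$ and volume at least $e^{-am}n$ exists with probability at most $Ce^{-am}$. Suppose there is one, with $m$ large. Reversing it if necessary, fewer than $n/2$ faces meet $A_{\lfloor m/3\rfloor}$ or its inner side. With conditional probability at least $e^{-am}$, the centre of the root face lies in the inner end.

Run a Brownian motion on the surface from that centre, and peel each boundary side when it is hit. Until the motion passes the outer boundary of $A_i$, the visited faces avoid $A_{i+1}$. For $i<m/4$ the filled holes avoid it too, since the outer side is connected and has more than $n/2$ faces. Once the motion has made a noncontractible loop in $A_{i+2}$, the unexplored part lies outside that loop. The annulus $A_{i+1}$ then shows that the later region insulates the earlier one.

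After first reaching the core curve of $A_{2i}$, the motion makes such a loop before leaving $A_{2i}$ with conditional probability at least $c$. So with probability at least $1/2$ there are times $t_0<\dots<t_l$, with $l\ge cm$, such that
$$E_{t_{i+1}}\text{ insulates }E_{t_i},\qquad|E_{t_0}|\ge e^{-am}n,\qquad|E_{t_l}|<n/2.\tag{3}$$

By Lemma 5, it is enough to bound the probability of (3) by $Ce^{-2am}$ in the UIPQ. Put $q=\max(2,\lfloor e^{-3am/2}\sqrt n\rfloor)$ and $q'=\lceil e^{am/2}\sqrt n\rceil$. By Lemma 6(2) and (3), outside an event of probability $Ce^{-2am}$, (3) implies $H_q\le t_0$ and $t_l<H_{q'}$.

Starting at $H_q$, take successive first insulation times. The $l$-th one occurs by time $t_l$, so its half-perimeter is at most $q'$. By Lemma 9, this has probability at most $(q'/q)^{1/2}(1-c)^l$. For small $a$ this is at most $Ce^{-2am}$. ∎

### 4.2 Sizes of faces

Let $\rho_f$ be the spherical derivative of the uniformizing map at the centre of the face $f$. Let $d_f$ be the largest degree of a vertex of $f$. Put $\ell_f=C_1d_f^{C_1}\rho_f$, with $C_1$ a large constant.

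**Lemma 11.**

1. *The face $f$ contains a disc of radius $c\rho_f$, and its sides have diameter at least $c\rho_f$. Its diameter and the lengths of its sides and medians are at most $\ell_f$.*
2. *A disc that meets $f$ and contains two face centres has radius at least $cd_f^{-C}\rho_f$.*
3. *If $f$ and $f'$ share a vertex of degree $d$, then $\rho_{f'}\le Cd^C\rho_f$.*
4. *Let $\Omega\subset\mathbb S^2$ be a domain containing $0,1,\infty$. If $g$ is univalent on $\Omega$ and fixes these points, then $\operatorname{diam}(\mathbb S^2\setminus g(\Omega))\le C\operatorname{diam}(\mathbb S^2\setminus\Omega)$.*

*Proof.* Use as charts the open faces and the flat balls of radius $0.7$ around the vertices. Each chart contains at most one centre, so it omits two marks. Koebe's theorems therefore hold in it for the spherical metric, with universal constants. Around a vertex of degree $d$ the conformal coordinate is $z^{4/d}$, so the ball of radius $0.6$ has hyperbolic radius $\log d+O(1)$ in its chart. These smaller balls and the central squares $[0.1,0.9]^2$ cover the surface. This gives (1)–(3).

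For (4), let $r=\operatorname{diam}(\mathbb S^2\setminus\Omega)$, which we may assume small. Rotate so that this set is near $0$. Write $g=M\circ g_0$ with $M$ Möbius and $g_0(z)=z+O(1/z)$. The area theorem gives $|g_0(z)-z|\le Cr$ on $\Omega$, and $g_0$ omits only points of modulus $O(r)$. The three fixed points then force $M$ to be within $O(r)$ of the identity. ∎

Part (4) says that changing the map inside a connected set that does not separate the marks changes the diameter of that set by a bounded factor.

**Lemma 12.** *For some $c_1>0$, the variable $W_n=\sum_f\ell_f^2e^{c_1d_f}$ satisfies $\sup_n\mathbb EW_n<\infty$.*

*Proof.* Let $a_n=\mathbb E\sum_f\ell_f^2$, which is at most $Cn^C$. For a vertex $y$ of degree $d_y$, let $\rho_y=\max_{f\ni y}\rho_f$.

Draw paths avoiding the vertices from the first mark to the other two. Colour each edge by the parities of its crossings with these two paths. Edges at $y$ of one colour do not separate the marks. So, for $k\ge2$, there are at least $\binom{\lceil d_y/4\rceil}k$ sets of $k$ edges at $y$ that do not separate them.

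Slit such a set open into a $2k$-gon, and fill it with a fixed dissection into $k-1$ squares. The operation can be undone from the new map and one dart of the dissection. By Lemma 11, the polygon has diameter at least $cd_y^{-C}\rho_y$. Its squared diameter is at most $k\sum\ell_f^2$, summed over its faces. Each face belongs to $O(k)$ copies of the dissection, and the number of marked maps grows by a factor at most $C^k$. Hence
$$\mathbb E\sum_y\rho_y^2d_y^{-C}\binom{\lceil d_y/4\rceil}k\le C^ka_{n+k-1}.\tag{4}$$

Since $\sum_f\rho_f^2\le C$, faces with $d_f\le d$ contribute at most $C(d)$ to $a_n$. Fix $k$ large and then $d$ large. By (4), the other faces contribute at most $\frac12a_{n+k-1}$. Iterating gives $\sup_na_n<\infty$. Now multiply (4) by $(2C)^{-k}$ and sum over $k$. ∎

For every set $\mathcal F$ of faces and every $d$, we obtain
$$\sum_{f\in\mathcal F}\ell_f^2\le Cd^C\operatorname{area}\Big(\bigcup\mathcal F\Big)+W_ne^{-c_1d}.\tag{5}$$

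**Lemma 13.** *There are random variables $\Lambda_n\ge\Xi_n+\log(e+W_n)$, with uniformly exponential tails, such that every disc containing $sn\ge2$ centres has radius at least $\exp(-C(\Lambda_n+\log(1/s))^2)$.*

*Proof.* Consider the closed subsets $\{|z|\le1\}$, $\{|z|\ge1\}$, $\{|z-1|\ge1\}$ and $\{|\arg z|\le\pi/6\}$ of the sphere. Let $s_0n$ be the least number of centres in one of them. Given two marks, the third is uniform, and this gives $\mathbb P(s_0<s)\le Cs$. The four sets have no common point, so each disc of some fixed radius $r_0$ misses one of them. Put $\Lambda_n=\Xi_n+\log(e+W_n)+\log(1/s_0)$.

Let $B(z,r)$ contain $sn\ge2$ centres, with $r<r_0$, and put $L=\Lambda_n+\log(1/r)$. A face of diameter at least $r$ has $d_f\le CL$. By Lemma 11, for $t\ge r$ every face meeting $B(z,t)$ has diameter at most $CL^Ct$. So between the radii $r$ and $r_0$ there is a neck of length at least $c\log(r_0/r)/\log L-1$ and volume at least $\min(s,s_0)n$. Proposition 10 gives $L\le C(\Lambda_n+\log(1/s))\log L$. ∎

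### 4.3 Proof of Theorem 3

The *dipole* $u=G(x,\cdot)-G(y,\cdot)$ is the voltage of a unit current from $x$ to $y$. Its increments are at most $1$, and its truncation to $[a,b]$ has energy at most $b-a$. Its sublevel and superlevel sets are connected. Since $G(x,\cdot)$ is the $\pi$-average over $y$ of these mean-zero functions, it suffices to bound their deviations from a median.

*The primal graph.* Extend $u$ bilinearly to each square. The energy in a square is at most half the sum of $du^2$ over its sides. The sets $\{u\le a\}$ and $\{u\ge b\}$ are continua, separated by an annulus of modulus at least $(b-a)^2/(b-a+4)$. The oscillation on a face is at most $2$. Bands of a large constant height, spaced $3$ apart, therefore form a neck. By Proposition 10,
$$\pi\big(|u-\operatorname{median}|>C(\Xi_n+t)\big)\le2e^{-t}.$$
Thus $\Gamma_n\le C\Xi_n$.

*The dual graph.* Suppose $\{u\le a\}$ and $\{u\ge b\}$ each have at least $sn\ge2$ faces. Their unions are continua of diameter at least $r$, the radius in Lemma 13. Choose points $z_1$ and $z_2$ in them. Draw circles around $z_1$ and $z_2$ with a common uniform radius in $[r/4,r/2]$. Join the circles along a circular arc from $z_1$ to $z_2$ with uniform initial direction.

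This random set connects the two continua. It meets a face $f$ at distance $t_f$ from $\{z_1,z_2\}$ with probability at most $C\ell_f/(r+t_f)$. Sum the increments of the truncated dipole along it and use Cauchy–Schwarz:
$$b-a\le C\sum_f\min\Big(1,\frac{\ell_f}{r+t_f}\Big)^2.$$
Faces with $d_f>d:=C(\Lambda_n+\log(1/r))$ contribute $O(1)$. By Lemma 11(1), the others contribute at most
$$Cd^C\int\big(r+\operatorname{dist}(z,\{z_1,z_2\})\big)^{-2}dz\le Cd^C\log(1/r).$$
So $b-a\le C(\Lambda_n+\log(1/s))^C$. Level sets with one face are handled by moving the level by $1$. It follows that $\Gamma_n^\dagger\le C\Lambda_n^C$. ∎

## 5 Coverings of finite quadrangulations by patches

### 5.1 Small discs are small for the graph distance

**Proposition 14.** *For every $\delta>0$ there is $r>0$ such that, for large $n$, with probability at least $1-3\delta$, every disc of radius $r$ has $D_n$-diameter at most $\delta$.*

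*Proof.* Work on $\mathcal G\cap\{\Lambda_n\le\Lambda\}$, where $\Lambda$ is chosen so that this event has probability at least $1-2\delta$. Constants may depend on $\delta$. Suppose $B(z,r)$ has $D_n$-diameter greater than $\delta$. It meets at least $cn^{1/4}$ faces, and only $O(r^{-2})$ faces have diameter at least $r$. So $B(z,2r)$ contains two centres.

Let $r_k=(2+2^{-k})r$, and let $s_kn$ be the number of centres in $B(z,r_k)$. Put $t_k=8^k\exp(c\sqrt{\log(1/r)})$. By Lemma 13, $s_0\le t_0^{-4}$ for small $r$ and large $n$. Since $s_k\ge1/n$, there is $k$ with
$$s_k\le t_k^{-4},\qquad s_{k+1}>t_{k+1}^{-4}.$$
With conditional probability at least $c2^{-k}t_k^{-4}$, the root centre lies in $B(z,r_{k+1})$, and Brownian motion from it surrounds $B(z,r)$ before leaving $B(z,r_k-2^{-k-2}r)$. Peel along this motion.

Call a face *large* if it meets $B(z,3r)$ and has diameter at least $2^{-k-2}r$. Put $L=k+\log(1/r)$. A large face has $d_f\le CL$. By Lemma 11, it lies in $B(z,CL^Cr)$ and contains a disc of radius $c2^{-k}L^{-C}r$. So there are at most $C4^kL^C$ large faces, which is $o(t_k)$ as $r\to0$, uniformly in $k$.

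Until the loop is completed, a filled hole that borders no large face lies in $B(z,r_k)$. Each side borders at most one hole. So only $o(t_k)$ of these holes have more than $n/t_k^4$ faces.

Let $q=\lceil\sqrt n/t_k\rceil$. If the conclusion of Lemma 7 holds, then $E_{H_q}$ does not contain $B(z,r)$, so $H_q$ comes before the loop is completed. The event of Lemma 6(3), with $s=\sqrt n/t_k^2$, then fails. By Lemmas 5, 6 and 7, the whole scenario has probability at most $Ce^{-ct_k}$. A bad disc therefore exists with probability at most $\sum_kC2^kt_k^4e^{-ct_k}$, which tends to $0$ with $r$. ∎

### 5.2 Patches and octaves

From now on $q$ is a power of $2$, and we use the following deterministic algorithm. Between $H_q$ and $H_{2q}$, the *height* of a vertex is its distance to $E_{H_q}$ in the explored region. Choose a boundary vertex of least height, and peel the side on its left until the vertex leaves the boundary. Then repeat. Ties are broken by a fixed rule that uses one reference side of $E_{H_q}$ and does not look inside it.

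We call $\Pi_q=E_{H_q}$ a *$q$-patch*. The steps between $H_q$ and $H_{2q}$ form the *octave* $O_q$. The perimeter at time $H_q$ is deterministic, so **the octaves are independent** under $\mathbb P_\infty$. In $Q_n$, we write $\Pi_q(x)$ for the patch grown from the dart $x$, when it exists and has fewer than $n/2$ faces.

Let $g_\Pi$ map the unit disc $\mathbb D$ conformally onto the interior of $\Pi$, sending $0$ to the root centre. The *core* of $\Pi$ is $g_\Pi(\mathbb D/100)$.

Call $O_q$ *$M$-good* if:

- it adds between $q^2/M$ and $Mq^2$ faces;
- the graph distance between $\Pi_q$ and the unexplored part $U$ of $\Pi_{2q}$ is at least $\sqrt q/M$;
- some continuous *cutoff* $\chi$, equal to $1$ on $\Pi_q$ and $0$ on $U$, has energy at most $M$ on the surface, on the vertices, and on the face centres.

This depends only on the octave.

**Lemma 15.** *For every $\beta>0$ there is $M$ such that $O_q$ is $M$-good with probability at least $1-\beta$ for all large $q$. Consequently, for every $\alpha$ and $R\ge1$,*
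$$\mathbb P_\infty(\text{the ball of radius }R\text{ at the root is not in the core of }\Pi_q)\le C_\alpha(R^2/q)^\alpha.\tag{6}$$

*Proof.* The volume bounds follow from Lemma 6. When $p_t\ge2$, each step closes the chosen vertex with probability at least $1/12$. No new boundary vertices of least height are created, so the least height increases by one in mean time $O(q)$. The octave lasts at least $\eta q^{3/2}$ steps with probability $1-O(\eta)$. This gives the distance bound.

By Lemma 5, we may realize $\Pi_{2q}$ in $Q_n$ with $n$ a large multiple of $q^2$. Proposition 14 then bounds the spherical distance between $\Pi_q$ and $U$ from below. A Lipschitz cutoff on the sphere has all three energies $O(1+W_n)$.

For (6), one good octave above $M^2(R+2)^2$ encloses the ball. Moduli are superadditive, so by Grötzsch's theorem a bounded number of further good octaves place it in the core. Use independence, with $\beta$ small in terms of $\alpha$. ∎

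*Good* now means $M$-good, for the $M$ corresponding to $\beta=2^{-23}$.

*Proof of the lower bound in Theorem 2.* We have $\tau(\varepsilon)\ge(\tau^{\rm rel}-1)\log(1/\varepsilon)$. It therefore suffices, for $4\le m\le n/6$, to produce with probability $ce^{-Cm}$ a function of variance at least $c$ and energy at most $C/m$.

Suppose $m\ge\frac14\log_2n$. Take two quadrangulations of sizes $\lfloor n/3\rfloor$ and $n-\lfloor n/3\rfloor-2m$. Slit their root edges and join them by a tube of circumference $2$ and length $m$. Such maps have probability at least $cn^{-C}12^{-2m}$. Use a function that is linear along the tube.

Otherwise, let $p$ be a power of $2$ close to $\eta\sqrt n$, with $\eta$ small, and let $q=2^{-m}p$. Explore the UIPQ until $H_p$. For a mean time of order $p^{3/2}$, each step then has probability at least $cp^{-3}q^{3/2}$ of jumping into $(q/2,q]$ while filling between $n/10$ and $n/5$ faces. Such a jump thus occurs with probability at least $c2^{-3m/2}$.

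Climb back to $q$, restart the algorithm, and require $m$ good octaves. This has probability at least $2^{-m}$. By Lemma 6(2), we may also require the total volume to be at most $n/3$. Lemma 5 transfers the event to $Q_n$. The average of the $m$ cutoffs is the required function. ∎

### 5.3 Covering every point

Let $x_1,x_2,\dots$ be independent uniform darts of $Q_n$.

**Proposition 16.** *Let $\delta>0$, let $j$ be large, and let $q$ be the largest power of $2$ below $2^{-j}\sqrt n$. There is $J$ such that the following holds with probability at least $1-2\delta$ for large $n$. Every $D_n$-ball of radius $4^{-j}$ lies in $\Pi_{2^{-j}q}(x_i)$ for some $i\le J$, where $\Pi_q(x_i)$ has $D_n$-diameter at most $\delta$ and at least $j/2$ of the octaves between these two patches are good.*

*This remains true for any stronger notion of goodness, possibly using independent randomness for each octave, that fails with probability at most $2^{-22}$.*

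*Proof.* Call a dart *suitable* if its $q$-patch has $D_n$-diameter at most $\delta$, and half of the octaves are good in each of the ranges $[4^{-j}q,2^{-j}q)$ and $[2^{-j}q,q)$. Its patch $\Pi_{2^{-j}q}$ then contains the ball of radius $c2^{-3j/2}$ around it.

By Lemmas 5 and 7, the expected fraction of unsuitable darts on $\mathcal G$ is $O(2^{-10j})$. By Lemma 8, with probability close to $1$, every ball of radius $4^{-j}$ holds a fraction at least $2^{-9j}$ of the darts. Most darts in every such ball are then suitable, and boundedly many samples form a net of suitable darts. ∎

In this situation the ball lies in the core of $\Pi_q(x_i)$. The average of the cutoffs equals $1$ on the ball, vanishes outside the patch, and has all three energies $O(1/j)$. When $\delta$ is smaller than the distances between marks, the complement of the patch is a continuum containing two marks. The ball then has small spherical diameter. This is the converse of Proposition 14.

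Hence $D_n$ is tight as a function on $\mathbb S^2\times\mathbb S^2$, and its limits are metrics $D$ inducing the usual topology. By (5), the measures $\sum_f\ell_f^2\delta_f$ are tight, and their limits $\mathfrak m$ are absolutely continuous.

We call a sequence of maps *convergent* if it has been coupled so that, almost surely, these objects converge and the stationary laws converge to some $\mu$. We include countably many other tight quantities as needed, such as $\Gamma_n$, $\Gamma_n^\dagger$ and the patches at the $x_i$. Every sequence has a convergent subsequence, by Skorokhod's theorem.

**Lemma 17.** *In a convergent sequence, functions on vertices or on faces that have bounded energy and satisfy the maximum and minimum principles in an open set are asymptotically equicontinuous on its compact subsets.*

*Proof.* Let $u$ be defined on vertices, and let $\chi$ be the averaged cutoff on faces. Then
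$$\int_0^1\sum_{e\in\partial\{\chi>t\}}|du(e)|\,dt\le\sum_e|d\chi(e)|\,|du(e)|\le Cj^{-1/2}.$$
So $u$ has oscillation $O(j^{-1/2})$ on a cycle surrounding the ball, and hence inside it. The dual case is the same. ∎

For $q\asymp\sqrt n$, the patch $\Pi_q(x_i)$ contains a disc of radius of order $1$ around its root, and its complement has diameter of order $1$. So its charts have univalent subsequential limits. Together with Lemmas 5 and 15, this shows that under $\mathbb P_\infty$ the following hold with probability tending to $1$, as $q\to\infty$ and then $K\to\infty$:
$$|\Pi_{2q}|\le Kq^2,\qquad g_{\Pi_{2q}}(\mathbb D/K)\subset\operatorname{int}\Pi_q\subset g_{\Pi_{2q}}((1-1/K)\mathbb D),\tag{7}$$
$$\text{faces meeting }g_{\Pi_q}(\tfrac12\mathbb D)\text{ have preimages of diameter at most }1/K.\tag{8}$$

### 5.4 Covering most of the spherical area

To resample patches we let the size vary. Let $\mathbb M_N$ give each unrooted marked quadrangulation with $n\le N$ faces a probability proportional to $12^{-n}$. The total weight is of order $\sqrt N$, and $n/N$ has a limit law on $(0,1)$. Given $n$, the map is distributed as $Q_n$, so the results above apply.

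In a marked map, consider explorations that never reveal or fill a marked face, whatever the sizes of the filled holes. There is at most one from each dart. A patch is *shielded* if such an exploration continues beyond it to the end of a good octave.

A map with a shielded $q$-patch is a pair $(\Pi,U)$, and being shielded depends only on $U$. Apart from the constraint $n\le N$, the weight of the pair is $\mathbb P_\infty(\Pi_q=\Pi)$ times a function of $U$. By Lemma 11(4), replacing $\Pi$ by another $q$-patch changes its diameter by a bounded factor.

**Proposition 18.** *Let $\mathcal A$ be a set of $q$-patches, possibly carrying independent extra randomness. The following hold when $q$ and $N/q^2$ are large.*

1. *Summing over shielded $q$-patches, $\mathbb M_N\big[\sum_{\Pi\in\mathcal A}\operatorname{diam}(\Pi)^2\big]\le Cq^2\,\mathbb P_\infty(\Pi_q\in\mathcal A)$.*
2. *For every $\delta>0$ there is $\beta>0$ with the following property. If $\mathbb P_\infty(\Pi_q\in\mathcal A)\ge1-\beta$, then with probability at least $1-\delta$ a uniform point of $\mathbb S^2$ lies in the cores of at least $\beta q^2$ patches of $\mathcal A$ that extend to shielded $2q$-patches.*
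3. *Summing over shielded $2q$-patches,*
$$\mathbb M_N\Big[\sum\operatorname{diam}(\Pi_q)^2\mathbf 1_{\Pi_q\in\mathcal A}\Big]\ge cq^2\,\mathbb P_\infty(\Pi_q\in\mathcal A,\ |\Pi_q|\le N/2).$$

*Proof.* We use the following observation. Suppose discs are centred at the root centres of distinct darts, and each contains at most $V$ centres. Then the concentric half-discs overlap at most $4V$ times, since the largest of the discs involved contains the centres of the others.

(1) Let the first good octave after the patch be $O_{q'}$, with $q'=2^jq$. Bound the diameter by that of $\Pi_{q'}$. The conditions imposed on $\Pi_{q'}$ have probability at most $8^{-j}\mathbb P_\infty(\mathcal A)$. Replace $\Pi_{q'}$ by a patch with at most $Cq'^2$ faces; these have total probability at least $1/2$. The new map has at most $CN$ faces, since $q'^2\le MN$.

The cutoff of the good octave and Teichmüller's modulus estimate show that the disc of radius $c\operatorname{diam}\Pi_{q'}$ around the root lies in $\Pi_{2q'}$. After the replacement, it contains $O(q'^2)$ centres. By the observation, the squared diameters then sum to $O(q'^2)$. The contribution of $j$ is thus at most $C4^j8^{-j}q^2\,\mathbb P_\infty(\mathcal A)$.

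(2) Fix a small $\eta$, and put $V=\eta^6q^2$, $R_0=\eta\sqrt q$ and $L=\sqrt N/q$. Let $z$ be the uniform point and $y$ a vertex of its face. Let $R=2^iR_0$ be minimal, with $i\ge0$, such that at least $V$ darts lie within distance $R$ of $y$. For each such dart $x$, let $q'=2^jq$ be minimal, with $j\ge0$, such that the ball of radius $2R$ around $x$ lies in the core of $\Pi_{q'}(x)$.

By Lemma 8, $R\le\sqrt q\,L^{1/16}$ with probability tending to $1$. Let $q_1\approx qL^{1/4}$ and $q_2\approx qL^{1/2}$ be powers of $2$. Discard a dart in each of three cases:

- its ball of radius $2\sqrt q\,L^{1/16}$ is not in the core of its $q_1$-patch;
- it has no good octave between $2q_1$ and $q_2$;
- its $q_2$-patch fails the conclusion of Lemma 7, applied with a small constant.

Outside an event of small probability, the expected number of discarded darts in the whole map is $O(NL^{-3})=o(V)$. We may also assume that $z$ is far from the marks. The remaining darts near $z$ then have shielded patches $\Pi_{q'}$ and $\Pi_{2q}$.

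For $(i,j)\ne(0,0)$, minimality imposes an event on $\Pi_{q'}(x)$. If $i\ge1$, its probability is $O((\eta^216^{-i})^\alpha)$, by Lemma 8. If $j\ge1$, it is $O((\eta^24^i2^{-j})^\alpha)$, by (6). In all cases it is $O(\eta^{2\alpha}2^{-\alpha(i+j)/2})$.

A patch contains $z$ with probability $O(\operatorname{diam}^2)$. Apply (1) at each scale $q'$, with $\alpha=5$. The expected number of remaining darts with $(i,j)\ne(0,0)$ or $\Pi_q\notin\mathcal A$ is at most $C(\eta^{10}+\beta)q^2$. This is much smaller than $V$ if $\beta=\eta^{10}$. Markov's inequality concludes.

(3) By (2), the sum over all patches has expectation at least $cq^2$ under $\mathbb M_{N/2}$. Resample $\Pi_q$. ∎

## 6 Proof of the convergence of Green functions

Fix a convergent sequence, with laws $Q_n$ or $\mathbb M_N$. We attach to its limit two measurable fields of real-linear maps. One describes discrete harmonic functions, and the other the LQG conformal structure. A single argument then shows that both are constant.

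Gradients are viewed as complex numbers in a conformal coordinate. In that coordinate, $\mathfrak m$ is multiplied by the squared conformal factor.

### 6.1 The electrical field

A *pair* on an open set $Z$ consists of a function $u$ on vertices and a function $v$ on faces such that
$$u(e^+)-u(e^-)=v(\text{left of }e)-v(\text{right of }e)$$
for every side $e$ of a face meeting $Z$. Its energy is the sum of $du(e)^2$ over these edges. We view $v$ as constant on faces, and $u$ as constant on the quarter-squares around each vertex.

By Lemma 17, pairs of bounded energy have, up to additive constants, locally uniform subsequential limits. Let $\mathfrak e$ be the limit of their energy measures. Cauchy–Schwarz and Lemma 11(1) give, for Borel sets $Y\subset Z$,
$$\int_Y\big(|\nabla u|+|\nabla v|\big)\le C\sqrt{\mathfrak e(Y)\mathfrak m(Y)}.\tag{9}$$
In particular, the limits belong to $W^{1,1}_{\rm loc}$.

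**Lemma 19.** *There is a measurable field $A$ such that every such limit, along any subsequence, satisfies $\nabla v=A\nabla u$ a.e. There is a countable family of limits whose gradients $\nabla u$ span the plane at almost every point.*

*Proof.* For each rational disc $B$ and $\xi\in\{1,i\}$, solve the discrete Dirichlet problem in $B$ with data $z\mapsto\xi\cdot z$. Include these solutions and their conjugates among the convergent quantities. By linearity we get a limit for every unit vector $\xi$. It satisfies $\mathfrak e(B)\le C\mathfrak m(B)$ and $\int_B\nabla u=\xi|B|$, because (9) for $u$ holds across $\partial B$.

Suppose that on a set $Y$ of positive area all these gradients are orthogonal to a measurable unit field. Shrinking $Y$, assume that the field is within $\eta$ of a fixed $\xi$, and that the density of $\mathfrak m$ on $Y$ is bounded independently of $\eta$. By (9),
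$$|B|=\int_B\xi\cdot\nabla u\le C\eta\,\mathfrak m(B)+C\sqrt{\mathfrak m(B)\mathfrak m(B\setminus Y)}.$$
For small $\eta$, this fails in small discs near a typical point of $Y$. So the gradients span.

Every limit $u$ is differentiable a.e., by the argument of Gehring and Lehto [GL]. Indeed, at a typical point its blow-ups converge in $W^{1,1}$ to a linear function. Along subsequences they converge uniformly on almost all horizontal and vertical lines, and hence everywhere by the maximum principle.

The discrete Caccioppoli inequality gives
$$\mathfrak e(B(z,r))\le Cr^{-2}\mathfrak m(B(z,3r))\big(\operatorname{osc}_{B(z,3r)}u\big)^2.$$
Together with (9), this shows that $\nabla u(z)=0$ implies $\nabla v(z)=0$ at a typical point $z$. The implication holds simultaneously for all linear combinations of finitely many limits. So the countable family defines a linear map $A(z)$, and every other limit obeys it. ∎

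### 6.2 The metric field

Couple $Q_n$ with an LQG sphere so that their GHP distance tends to $0$. Along subsequences, approximate isometries converge to a measure-preserving isometry $\Psi$ from $(\mathbb S^2,D,\mu)$ to an LQG sphere. Since $\Psi$ is a homeomorphism of $\mathbb S^2$, we may take the approximate isometries $\xi_n$ to be homeomorphisms. Reflecting the LQG sphere if necessary, they preserve orientation. We will show that $\Psi$ is Möbius.

We use [GMS, Theorem 1.1]. It states that on an LQG sphere, the random walk on the Voronoi cells of a Poisson process of intensity $\lambda\mu$ converges to Brownian motion modulo time change as $\lambda\to\infty$. The conditional laws given the surface converge in probability, uniformly in the starting point.

This has the following consequence. *Given two LQG spheres on one probability space, almost surely every measure-preserving local isometry between connected open subsets is conformal or anticonformal.* Indeed, along a deterministic sequence of intensities, the convergence holds a.s. on both spheres. Given an isometry, couple the Poisson processes through it. The walks agree locally, so the isometry maps Brownian paths to Brownian paths and preserves harmonic functions. The statement is unaffected by independent rescaling or by absolutely continuous changes of law.

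To make $\Psi$ a property of patches, we *decorate* them. Given a $q$-patch $\Pi$, take the least $k\ge1$ such that $n=4^kq^2>2|\Pi|$. Independently of everything else, sample $(Q_n,\xi_n)$ conditioned on $\Pi_q=\Pi$. We call this map the *completion*, and keep the restriction $\xi_\Pi$ of $\xi_n$ to $\Pi$. To decorate an octave, first attach an independent inner patch.

The index $k$ is tight. By Lemma 5, for each $k$ the completion has bounded density with respect to $(Q_n,\xi_n)$. So for $q\asymp\sqrt n$, the patch at a uniform dart converges along subsequences to an open set shared by two LQG spheres. Consequently,
$$\text{every limit of }\xi_\Pi\text{ is }\Psi\text{ followed by a conformal map.}\tag{10}$$

**Lemma 20.** *The map $\Psi$ is a.s. quasiconformal.*

*Proof.* We use [N, Theorem 1.2]. It states that a homeomorphism is quasiconformal if every point has arbitrarily small open neighbourhoods which, together with their images, have uniformly bounded eccentricity. A set has eccentricity at most $H$ if it lies between a disc and its concentric dilation by $H$.

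Strengthen the definition of a good octave as follows. In its completion, points at graph distance at least $\sqrt q/(10M)$ must be at spherical distance at least $1/M'$, both before and after applying $\xi_n$. For large $M'$, Proposition 16 still applies. So every point $z$ is surrounded by arbitrarily small limits of such octaves.

In such a limit, choose a Jordan curve $\gamma$ that separates the two sides and stays at a distance of at least a third of the guaranteed width from each. In either coordinate of the completion, the octave contains all discs of radius $1/M'$ centred on $\gamma$. The two changes of coordinates to the ambient sphere are conformal: the first as a limit of conformal maps, and the second by (10).

Koebe's theorem along a chain of boundedly many discs gives $\operatorname{diam}\gamma\le H\operatorname{dist}(z,\gamma)$, and likewise for the images under $\Psi$. Here $H$ depends only on $M'$. The inside of $\gamma$ is the required neighbourhood. ∎

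Thus the maps $u+iv=f\circ\Psi$, with $f$ holomorphic, satisfy an equation $\nabla v=A\nabla u$, and their gradients span a.e. We call this $A$ the *metric field*. It is complex-linear exactly where $\bar\partial\Psi=0$, and there it equals $i$.

### 6.3 Both fields are constant

We treat the two fields together. Let $Z$ be an open subset of a decorated patch. A function $u+iv$ is *admissible* on $Z$ if:

- in the electrical case, it is a pair of energy at most $1$;
- in the metric case, it equals $f\circ\xi_\Pi$ with $f$ holomorphic and $|f|\le1$ on $\xi_\Pi(Z)$.

In the metric case, $\mathfrak m$ will stand for Lebesgue measure.

Let $\psi$ be univalent on $\mathbb D$, with $\psi(0)=0$ and $|\psi'(0)|=1$. These maps form a compact family. Use $\psi\circ g_\Pi^{-1}$ as a coordinate on the patch. For a square $Z$ of side $t$ and a real-linear map $A_0$, put
$$\Theta(Z,A_0)=\sup\frac1t\Big|\int\chi\,(\nabla v-A_0\nabla u)\Big|.$$
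The supremum is over admissible functions and over $1/t$-Lipschitz functions $\chi$ vanishing outside $Z$. Derivatives are distributional.

Call the patch *$\epsilon$-flat of type $(A_0,\psi)$* if $\Theta(Z,A_0)\le\epsilon$ for all axis-parallel squares $Z\subset\psi(\frac12\mathbb D)$ of side at least $\epsilon$. For $a\in\mathbb C$, call it *$(\epsilon,a)$-isotropic* if it is $\epsilon$-flat of type $(a,\psi)$ for every $\psi$. These are properties of the decorated patch alone.

**Lemma 21.** *In a convergent sequence, consider the patches at a uniform dart, with $q\asymp\sqrt n$. Suppose their charts and decorations converge, and let $(A_k,\psi_k)\to(A_0,\psi)$.*

1. *If the patches are $\epsilon_k$-flat of type $(A_k,\psi_k)$, with $\epsilon_k\to0$, then $A=A_0$ a.e. on $\psi(\frac12\mathbb D)$ in the limiting coordinate.*
2. *If squares $Z_k$ converge to a square $Z$ of side $t>0$, then for every $\eta>0$,*
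$$\limsup\Theta(Z_k,A_0)\le\frac{C(1+|A_0|)}t\Big(\eta\,\mathfrak m(Z)^{1/2}+\mathfrak m\big(Z\cap\{|A-A_0|>\eta\}\big)^{1/2}\Big).$$

*Proof.* (1) On a small square, each function of the spanning family is a constant multiple of a limit of admissible functions. In the metric case this uses (10). So it satisfies $\nabla v=A_0\nabla u$.

(2) Extract a limit of near-maximizers, by Lemma 17 or Montel's theorem. The integrals converge, since $\chi$ vanishes on the boundary and the functions are bounded in variation or in supremum norm. The limit satisfies $\nabla v=A\nabla u$. Split $Z$ according to whether $|A-A_0|>\eta$. Then use (9), or the Caccioppoli bound $\int\chi^2(|\nabla u|^2+|\nabla v|^2)\le C$ for bounded quasiregular maps. ∎

**Proposition 22.** *There is a deterministic $a\in\mathbb C$ such that, in every convergent sequence of $Q_n$, the electrical field equals $a$ and the metric field equals $i$, a.s. and a.e.*

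*Proof.* Start with an arbitrary convergent sequence of laws $\mathbb M_N$, and with either field. For $s>0$, let $q$ be a power of $2$ nearest to $s\sqrt N$.

*Step 1: typical patches are flat.* We claim that for every $\omega>0$ there is $b$ such that, for all $\epsilon>0$,
$$\limsup_{s\to0}\limsup_N\mathbb P_\infty\big(\Pi_q\text{ is not }\epsilon\text{-flat of any type with }|A_0|\le b\big)\le\omega.\tag{11}$$

Call such patches *bad*. If their probability exceeds $\omega$, the sum in Proposition 18(3) for bad patches has expectation at least $c\omega q^2$. By Proposition 18(1), we may choose $K=K(\omega)$ so that half of this comes from patches satisfying (7).

For these, Koebe's theorem shows that the core of $\Pi_q$ contains the disc of radius $c_K\operatorname{diam}\Pi_q$ around the root. The half-discs overlap at most $4Kq^2$ times. Let $z$ be a uniform point of the sphere. The number of bad half-discs containing $z$ is therefore at most $4Kq^2$, and has mean at least $c(\omega)q^2$.

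On the other hand, $z$ is a.s. a point of approximate continuity of $A$ and a Lebesgue point of the density of $\mathfrak m$. Choose $b$ so that $|z|,|A(z)|\le b$ with probability very close to $1$. A patch with at most $Kq^2$ faces and with $z$ in its core has small $|g_\Pi'(0)|$ when $s$ is small, because $\mu$ has full support. Take $\psi=(g_\Pi-g_\Pi(0))/|g_\Pi'(0)|$. By Lemma 21(2), all but $o(N)$ of these patches are $\epsilon$-flat of type $(A(z),\psi)$, outside an event of arbitrarily small probability. This contradicts the lower bound on the mean, and proves (11).

*Step 2: flat patches are isotropic.* Let $s_k\to0$, and let $N_k$ grow fast enough along our sequence. By (11), the corresponding patches $\Pi_{q_k}$ are, with probability tending to $1$, $\epsilon_k$-flat of some type $(A(\Pi),\psi(\Pi))$. Here $\epsilon_k\to0$ and $A(\Pi)$ is tight. Pass to a subsequence along which $A(\Pi)$ converges in law.

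Fix a large $j$ and take a convergent subsequence of $\mathbb M_{4^jq_k^2}$. By Proposition 16, with probability $1-o_j(1)$ the sphere is covered by the cores of finitely many patches $\Pi_{q_k}(x_i)$. By Lemma 5, they are all flat with probability tending to $1$. By Lemma 21(1), the new limiting field is constant in a conformal coordinate near every point of the sphere.

Write this field as $\zeta\mapsto a\zeta+b\bar\zeta$. The quantities $a$ and $|b|$ do not depend on the coordinate, so they are constant on the sphere. If $b\ne0$, the positive eigenline of $\zeta\mapsto b\bar\zeta$ is a continuous line field on $\mathbb S^2$. No such field exists, so $b=0$.

In particular, $A(\Pi_{q_k}(x_1))$ and $A(\Pi_{q_k}(x_2))$ have the same complex-linear limit, with probability $1-o_j(1)$. By the product form of the weights, the first patch and its complement are within $o_j(1)$ of being independent, in total variation. By Lemma 7, the second patch lies in that complement and is determined by it and $x_2$, with probability $1-o_j(1)$.

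Letting $j\to\infty$, the limit law of $A(\Pi)$ is a point mass at some $a\in\mathbb C$. For the metric field, $a=i$. Lemma 21(2) and Lemma 5 now give, for every $\epsilon$,
$$\mathbb P_\infty\big(\Pi_{q_k}\text{ is }(\epsilon,a)\text{-isotropic}\big)\longrightarrow1.\tag{12}$$

*Step 3: back to larger scales.* First consider the metric field of the original sequence. The diagonal sequence in Step 2 was arbitrary, so (12) holds as $N\to\infty$ and then $s\to0$. Apply Proposition 18(2) to isotropic patches with at most $Kq^2$ faces, and use (10). With probability tending to $1$ as $s\to0$, a uniform point lies in a square $Z$ of side $t=o(1)$ on which $u+iv=\Psi$ satisfies
$$\Big|\int\chi\,(\nabla v-i\nabla u)\Big|=o\big(t\operatorname{osc}_Z\Psi\big)$$
for all the test functions $\chi$. At a point of differentiability, this forces $\bar\partial\Psi=0$. So the metric field equals $i$.

For the electrical field, take *any* convergent sequence $\mathbb M_N$. Fix $\epsilon$, fix $q=q_k$ with $k$ large, and let $N\to\infty$. Apply Proposition 18(2) to the $(\epsilon,a)$-isotropic patches that have at most $Kq^2$ faces and satisfy (8), with $K\ge1/\epsilon$.

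Each point of the core of such a patch lies in a dyadic square $Z\subset\mathbb C$ whose side $t_Z$ is between $|g_\Pi'(0)|/20$ and $|g_\Pi'(0)|/10$. It satisfies $\Theta(Z,a)\le\epsilon$, and the faces meeting it have diameter $O(\epsilon t_Z)$. Keep the maximal such squares. In a bounded region they are disjoint, their sides tend to $0$, and they cover all but an arbitrarily small expected area.

Let $\chi_Z=\min(1,\operatorname{dist}(\cdot,Z^c)/(\sqrt\epsilon\,t_Z))$. Consider a pair of bounded energy, with energy $\mathcal E_Z$ on $Z$. Each face meets boundedly many squares, so
$$\sum_Z\Big|\int\chi_Z(\nabla v-a\nabla u)\Big|\le\sqrt\epsilon\sum_Zt_Z\,\mathcal E_Z^{1/2}\le C\sqrt\epsilon.$$
The faces meeting $\{\sum\chi_Z<1\}$ have small total area. By (5) and Cauchy–Schwarz, they carry a small part of $|\nabla u|+|\nabla v|$. So every limit satisfies $\nabla v=a\nabla u$ as distributions. The electrical field thus equals the same constant $a$ for every sequence.

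*Step 4: fixed sizes.* Let $q\to\infty$ along any sequence. Apply Step 3 and Lemma 21(2) to $\mathbb M_{4^jq^2}$, and then Lemma 5 as $j\to\infty$. This shows that (12) holds along all powers of $2$. In a convergent sequence of $Q_n$, Proposition 16 and Lemma 5 then cover the sphere by cores of isotropic patches. Lemma 21(1) concludes. ∎

### 6.4 Proof of Theorem 4

Take a convergent sequence. By Lemma 20 and Proposition 22, $\Psi$ is Möbius, which gives assertion (1). Assertion (2) follows from Theorem 3 and the choice of coupling. Reflection preserves the law of $Q_n$ and changes $a$ into $-\bar a$. Hence $a=i\sigma$ with $\sigma$ real.

*Convergence of dipoles.* Let $u_n$ be the dipole between vertices $x_n\to x$ and $y_n\to y\ne x$. Apply Lemma 17 to its truncations to intervals of length $1$. This shows that $u_n$ is asymptotically equicontinuous away from $x$ and $y$. It is locally bounded there by the $L^3$ bound, and so has locally bounded energy.

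A limit $u$ has local conjugates $v$ with $\nabla v=i\sigma\nabla u$, and $v$ has period $-1$ around $x$. Thus $\sigma\ne0$ and $u$ is harmonic away from $x$ and $y$. By the maximum principle, $u$ is bounded below near $x$ and above near $y$. Bôcher's theorem and the value of the period give $\sigma>0$ and
$$u=\sigma^{-1}\big(G_\mu(x,\cdot)-G_\mu(y,\cdot)\big).$$
The additive constant is fixed by $\int u\,d\mu=0$.

Average over $y$, using the $L^3$ bound and the symmetry of $G_n$ for uniform integrability. This gives $G_n(x_n,z_n)\to\sigma^{-1}G_\mu(x,z)$ whenever $z_n\to z\ne x$. Exchanging the roles of $u$ and $v$ gives $G_n^\dagger\to\sigma G_\mu$.

*The inequality $\sigma>1$.* Let $Y_n$ be the union of the faces incident to a vertex of degree one. Slitting an edge and inserting a pendant edge creates such a face. By Lemma 11(4),
$$\mathbb E\sum_{f\subset Y_{n+1}}\ell_f^2\ge c\,\mathbb E\sum_{f\in Q_n}\rho_f^2.$$
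The right side is bounded below, since $\sum_f\ell_f^2\ge c$ and $\mathbb EW_n\le C$. By (5), $\mathbb E\operatorname{area}(Y_n)\ge c$.

Extend the dipole $u_n$ bilinearly. In each face, half the sum of $du_n^2$ over the sides is at least the Dirichlet integral. In a face of $Y_n$ away from the poles, three corners have equal values, and the ratio is $3/2$.

On a band $B=\{|u|<t\}$, the discrete energy is asymptotically at most $2t=\sigma\int_B|\nabla u|^2$. Use the inequality $w|\xi|^2\ge2\xi\cdot\nabla u-w^{-1}|\nabla u|^2$, with $w=1+\frac12\mathbf 1_{Y_n}$ and $\xi=\nabla u_n$. Weak convergence of the gradients gives
$$(\sigma-1)\int_B|\nabla u|^2\ge\frac13\limsup_n\int_{B\cap Y_n}|\nabla u|^2.$$
The gradient of $u$ never vanishes. So for large $t$, the right side is positive with positive probability. Hence $\sigma>1$. ∎
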